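\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\sG}{\mathscr G}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ga}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\td}{tr.deg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Weakly commensurable subgroups]{Weakly commensurable subgroups with large trace field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1$ and $\Gamma_2$ be weakly commensurable finitely generated Zariski-dense subgroups of simple adjoint groups of rank $r$ in characteristic zero, and let $K$ be their common trace field. We show that if $K$ has transcendence degree $\geqslant r+3$, then the algebraic hulls of $\Gamma_1$ and $\Gamma_2$ are $K$-isomorphic, unless they are the split groups of types $\textsf{B}_r$ and $\textsf{C}_r$. For such fields, this proves the finiteness conjecture of Prasad and Rapinchuk for all types, with uniqueness in place of finiteness. The main tool is a theorem of Noether--Lefschetz type for the cameral covers of suitable elements of $\Gamma_1$.
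\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic zero, and let $\Gamma$ be a finitely generated Zariski-dense subgroup of a simple adjoint $F$-group. The \emph{trace field} $K$ of $\Gamma$ is generated by the traces $\Tr\Ad\gamma$, $\gamma\in\Gamma$. By a theorem of Vinberg \cite{Vin}, it depends only on the commensurability class of $\Gamma$, and $\Gamma$ lies in $\sG(K)$ for a canonical $K$-form $\sG$ of the ambient group, called the \emph{algebraic hull} of $\Gamma$. This paper is concerned with the following question:

\vskip2mm
\noindent $(*)$ \ {\it To what extent do the eigenvalues of the elements of $\Gamma$ determine the $K$-group $\sG$?}
\vskip2mm

The appropriate way to compare eigenvalues was found by Prasad and Rapinchuk \cite{PR} in their work on isospectral and length-commensurable locally symmetric spaces. Two semi-simple elements $\gamma_i\in G_i(F)$ $(i=1,2)$ are \emph{weakly commensurable} if $\chi_1(\gamma_1)=\chi_2(\gamma_2)\neq1$ for some characters $\chi_i$ of maximal tori containing $\gamma_i$. Two subgroups are weakly commensurable if every semi-simple element of infinite order in either of them is weakly commensurable to such an element in the other. Weakly commensurable finitely generated Zariski-dense subgroups have the same trace field, and the ambient groups either have the same type or are of types $\textsf{B}_r$ and $\textsf{C}_r$ \cite[Theorems 1 and 2]{PR}. The expected answer to $(*)$ is the central conjecture on \emph{eigenvalue rigidity} (see \cite{R-ICM}, \cite[\S1]{CRR1}).

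\vskip2mm
\noindent {\bf Finiteness conjecture.} {\it The finitely generated Zariski-dense subgroups that are weakly commensurable to a given one have only finitely many algebraic hulls, up to $K$-isomorphism.}
\vskip2mm

Let us review the earlier work.

\vskip1mm
\noindent $\bullet$ {\it Number fields.} Here the conjecture is known. Uniqueness fails even for arithmetic groups: in types $\textsf{A}_n$, $\textsf{D}_{2n+1}$ $(n>1)$ and $\textsf{E}_6$ there are weakly commensurable arithmetic groups with nonisomorphic hulls \cite{PR}, \cite{R-ICM}.

\vskip1mm
\noindent $\bullet$ {\it Good reduction.} Chernousov, A.~Rapinchuk and I.~Rapinchuk \cite{CRR2} showed that all the hulls in question have good reduction at a fixed divisorial set of places of $K$. So the conjecture would follow from the finiteness of the set of forms with good reduction \cite[Conjecture A]{CRR1}. Over arbitrary finitely generated fields, the latter is known only for inner forms of type $\textsf{A}$ (see \cite{RR}). In transcendence degree one it was proved in \cite{CRR1} for spinor groups, some unitary groups and type $\textsf{G}_2$, and further cases were added in \cite{CRR2}, \cite{IRap}. In higher transcendence degree this approach meets the open problem of the finiteness of unramified cohomology in degrees $\geqslant3$.

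\vskip2mm

Our result applies to all types, and does not go through Conjecture A.

\begin{thm}\label{T:main}
Let $\Gamma_1$ and $\Gamma_2$ be weakly commensurable finitely generated Zariski-dense subgroups of simple adjoint $F$-groups of rank $r$, with trace field $K$ and algebraic hulls $\sG_1$ and $\sG_2$. Assume that $\td_\Q K\geqslant r+3$. Then either $\sG_1\simeq\sG_2$ over $K$, or $\sG_1$ and $\sG_2$ are the split groups of types $\textsf{B}_r$ and $\textsf{C}_r$, in some order.
\end{thm}

Two consequences are immediate.

\begin{cor}
The finiteness conjecture holds for subgroups of rank $r$ groups whose trace field has transcendence degree $\geqslant r+3$. Moreover, at most one hull of each type occurs.
\end{cor}

\begin{cor}
Let $\Gamma_1,\Gamma_2$ be weakly commensurable finitely generated Zariski-dense subgroups with trace field $K$.

{\rm (i)} If their hulls are $\mathrm{PGL}_{1,A_1}$ and $\mathrm{PGL}_{1,A_2}$ for central simple algebras of degree $n$, and $\td_\Q K\geqslant n+2$, then $A_2$ is isomorphic to $A_1$ or to $A_1^{\mathrm{op}}$.

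{\rm (ii)} If their hulls are $\mathrm{SO}(q_1)$ and $\mathrm{SO}(q_2)$ for quadratic forms of dimension $2r+1$, and $\td_\Q K\geqslant r+3$, then $q_1$ and $q_2$ are similar.
\end{cor}

Part (i) cannot be obtained by comparing maximal tori, because algebras of the same degree that generate the same subgroup of $\Br(K)$ have the same maximal \'etale subalgebras over every extension of $K$. For a fixed finitely generated group, the Zariski-dense representations not covered by the theorem lie on countably many subvarieties of dimension $\leqslant r+2$ of the character variety. We do not settle the conjecture for $1\leqslant\td_\Q K\leqslant r+2$, and we prove nothing new about Conjecture A.

Here is the idea of the proof. Choose $a\in\Gamma_1$ with $r$ algebraically independent eigenvalues, and treat these eigenvalues as constants. Then $K$ becomes the function field of a variety $X$ of dimension $\geqslant3$, and the centralizer $S$ of $a$ is constant along $X$. The elements $\prod b_ia^{n_i}b_i^{-1}$ of $\Gamma_1$ now belong to an algebraic family parametrized by a power of $S$, however thin $\Gamma_1$ may be. For suitable exponents, the cameral cover of such an element has the same divisor classes as that of the whole family. This allows us to spread the embedding of \emph{one} torus into $\sG_2$ over the family, and then to compare $\sG_2$ with $\sG_1$ near the identity element.

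Several ingredients adapt known ideas. Controlling divisor classes by monodromy goes back to Lefschetz and, over small fields, to Terasoma \cite{Ter}. Specialization along powers of an element is in the spirit of the toric Bertini theorems of Zannier \cite{Zan} and Fuchs, Mantova and Zannier \cite{FMZ}. We use the mixing argument of Gowers \cite{Gow} and the theory of regular centralizers \cite{Kos}, \cite{DG}, \cite{Ngo}. The use of the Raghunathan--Ramanathan theorem follows \cite{CRR2}.

In \S\ref{S:family} we construct the family, and in \S\ref{S:spec} we prove the specialization theorem. The local results are collected in \S\ref{S:local}, and Theorem \ref{T:main} is proved in \S\ref{S:proof}.

\vskip2mm
\noindent {\bf Notations and conventions.} Cohomology of schemes is \'etale. We write $X^*(T)$ and $X_*(T)$ for the characters and cocharacters of a torus $T$, and $[n]$ for its $n$th power map. A semi-simple group has \emph{good reduction} at a discrete valuation if it extends to a semi-simple group scheme over the completed valuation ring. The reduction is then unique up to isomorphism \cite{Nis}. Throughout, the hypotheses of Theorem \ref{T:main} are in force, $G$ is the simply connected cover of $\sG_1$, $\g=\Lie G$, $\Gamma\subset G(K)$ is the pre-image of $\Gamma_1$, and $H=\sG_2$. The image of $\Gamma$ has finite index in $\Gamma_1$, so $\Gamma$ is finitely generated and Zariski-dense with trace field $K$.

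\section{A family of elements and its cameral covers}\label{S:family}

\noindent {\bf 1. A constant torus.} For a subfield $k\subset K$, let $J$ be the $K$-group of first-order jets of sections of $G$ relative to $k$. It is an extension of $G$ by $\g\otimes\Omega_{K/k}$, and taking jets is a homomorphism $j\colon G(K)\to J(K)$.

\begin{lemma}\label{L:jets}
The subgroup $j(\Gamma)$ is Zariski-dense in $J$.
\end{lemma}
\begin{proof}
Its closure maps onto $G$, so it meets $\g\otimes\Omega_{K/k}$ in $\g\otimes\Omega'$ for a subspace $\Omega'$. If $\Omega'$ is proper, take a nonzero $k$-derivation $\partial$ of $K$ that vanishes on it. In the corresponding quotient $G\ltimes\g$ of $J$, the closure of $j(\Gamma)$ is a Levi subgroup, hence is conjugate to $G$. Then $\partial\Tr\Ad\gamma=0$ for all $\gamma\in\Gamma$, which is impossible since these traces generate $K$.
\end{proof}

Apply the lemma with $k=\Q$. It gives a regular semi-simple $a\in\Gamma$ such that the differentials of the coefficients of the characteristic polynomial of $\Ad a$ span an $r$-dimensional space. From now on, $k$ is the algebraic closure in $K$ of the field generated by these coefficients. Thus
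$$e:=\td_kK\geqslant3.$$
The map $\chi\mapsto\chi(a)$ embeds the character group of the centralizer of $a$ into $\bar k^\times$, compatibly with the Galois action. So this centralizer is $S_K$ for a $k$-torus $S$, and $a\in S(k)$ generates a Zariski-dense subgroup. Let $\ell/k$ be the splitting field of $S$.

Choose a smooth affine geometrically integral $k$-variety $X$ with $k(X)=K$. Shrinking $X$, we may assume the following:
\begin{itemize}
\item $G$ and $H$ are semi-simple group schemes over $X$, with $\Gamma\subset G(X)$ and $\Gamma_2\subset H(X)$;
\item $S_X$ is a maximal torus of $G$, and $G_{X_\ell}=G_0\times X_\ell$ with $G_0$ split;
\item $\Omega_{X/k}$ is free, and the functions $\Tr\Ad\gamma$ $(\gamma\in\Gamma)$ separate the geometric points of $X$.
\end{itemize}
The group of jets at any point $x$ of $X_\ell$ is then $J_0=G_0\ltimes(\Lie G_0)^e$. We write $j_x$ for the jet at $x$.

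Given $b_1,\dots,b_m\in\Gamma$, we put $P=S^m$ and
$$\gamma_s=\prod_{i=1}^mb_is_ib_i^{-1}\quad\text{for } s=(s_1,\dots,s_m)\in P.$$
This defines a section $\gamma$ of $G$ over $X\times P$. If the $s_i$ are powers of $a$, then $\gamma_s\in\Gamma$.

\begin{lemma}\label{L:dom}
After shrinking $X$, one can choose the $b_i$ so that $\sum\Ad(b_i)\Lie S_K=\g$ and the map $s\mapsto(j_x\gamma_s,j_y\gamma_s)\in J_0\times J_0$ is dominant for all geometric points $x\neq y$.
\end{lemma}
\begin{proof}
The group $J_0$ is perfect, and each of its nontrivial quotients maps onto the adjoint group of $G_0$. By Lemma \ref{L:jets}, the $j(\Gamma)$-conjugates of $j(S)$ generate a normal subgroup of $J$, hence all of $J$. So a finite product of them is dense. After shrinking $X$, the same holds at every point $x$. As $\langle a\rangle$ is dense in $S$, each $j_x(\Gamma)$ is dense in $J_0$.

For $x\neq y$, the image of $\Gamma$ is dense in $J_0\times J_0$. Otherwise, by Goursat's lemma, the adjoint traces would agree at $x$ and $y$. So the conjugates of $S$ generate $J_0\times J_0$, and some list $(b_i)$ works for the pair $(x,y)$. Dominance is an open condition on $(x,y)$ and is preserved when the list is lengthened. Hence one list works for all pairs. The first condition can be achieved because $\g$ is an irreducible $\Gamma$-module.
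\end{proof}

We take the list given by the lemma, repeat it $4\dim J_0+2e$ times, and use $(b_i)$, $m$, $P$ and $\gamma$ for the result. By an \emph{isogeny} of $P$ we will mean a map $\nu(s)=(s_1^{\nu_1},\dots,s_m^{\nu_m})$ with all $\nu_i\geqslant1$.

\vskip2mm
\noindent {\bf 2. Geometry of the family.} Let $\Omega\supset\ell$ be an algebraically closed field, and let $Y\to J_0$ be a quasi-finite morphism from an irreducible $\Omega$-variety. For $s\in P$, let $Y_s$ be the pull-back of $Y$ under $x\mapsto j_x\gamma_s$. Its expected dimension is $\delta=e+\dim Y-\dim J_0$.

\begin{prop}\label{P:geom}
The following statements hold over $\Omega$, both for $\gamma$ and for its pull-back by any isogeny of $P$.

{\rm (i)} The map $X\times P\to X\times J_0$, $(x,s)\mapsto(x,j_x\gamma_s)$, is flat and surjective with geometrically irreducible fibers.

{\rm (ii)} Let $\delta\geqslant1$. For $s$ outside a closed subset of codimension $\geqslant\delta$, the scheme $Y_s$ has dimension $\delta$ and exactly one geometric component of this dimension.

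{\rm (iii)} Let $\delta\geqslant2$. For generic $s$, the Picard variety of a smooth projective model of this component is constant, i.e.\ comes from an abelian variety over $\Omega$.
\end{prop}
\begin{proof}
We spread the data out over a finitely generated ring and count points over finite fields $\F_q$ of large characteristic. The implied constants do not depend on $q$ or on the points $x,y$. We give $P(\F_q)$ the uniform probability measure.

Let $x\neq y$ be in $X(\F_q)$, and put $\mathsf J=J_0(\F_q)^2$. The law of $(j_x\gamma_s,j_y\gamma_s)$ is a convolution of $4\dim J_0+2e$ measures, each the image of a uniform measure under a dominant morphism. Each factor $\mu$ is therefore the sum of a measure of mass $O(q^{-1})$ and a measure of bounded density. The group $J_0(\F_q)$ is generated by the conjugates of $G_0(\F_q)$. So by \cite{LS}, every nontrivial irreducible complex representation $\pi$ of $\mathsf J$ has dimension $\geqslant(q-1)/2$. The Plancherel formula then bounds the operator norm of $\pi(\mu)$ by $O(q^{-1/2})$. By Fourier inversion,
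\begin{equation}\label{E:equi}
\mathrm{Prob}\big((j_x\gamma_s,j_y\gamma_s)=z\big)=|\mathsf J|^{-1}\big(1+O(q^{-e})\big)\quad\text{for all }z\in\mathsf J.
\end{equation}

(i) By (\ref{E:equi}), the fiber over every $\F_q$-point has $q^{\dim P-\dim J_0}(1+o(1))$ points. By the Lang--Weil estimates and constructibility, every geometric fiber has the expected dimension and a single component of that dimension. Since the source and the target are smooth, the map is flat and the fibers have no smaller components.

(ii) Put $N(s)=|Y_s(\F_q)|=\sum_xf(j_x\gamma_s)$, where the bounded function $f$ counts the points in the fibers of $Y\to J_0$. By (\ref{E:equi}),
\begin{equation}\label{E:var}
\mathbb E(N)=q^\delta(1+o(1)),\qquad\mathrm{Var}(N)=O(q^\delta).
\end{equation}
So $|N(s)-q^\delta|\geqslant q^\delta/2$ has probability $O(q^{-\delta})$. Consider a stratum of the constructible set where the conclusion fails. For suitable arbitrarily large $q$, all geometric components of $Y_s$ are defined over $\F_q$ for a positive proportion of the points $s$ of the stratum. These points satisfy the last inequality. Hence the stratum has codimension $\geqslant\delta$.

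(iii) Over a dense open subset of $P$, choose a smooth projective family of models, and let $\mathcal H$ be the local system formed by their $H^1$. By Deligne's theorems \cite{Weil2},
$$N(s)=q^\delta-q^{\delta-1}\Tr(\mathrm{Fr}_s\,|\,\mathcal H)+O(q^{\delta-1}).$$
As $\delta\geqslant2$, it follows from (\ref{E:var}) that this trace has bounded variance. The system $\mathcal H$ is pure of weight one, hence geometrically semi-simple. Write $\mathcal H=\mathcal H_0\oplus\mathcal H_1$, with $\mathcal H_0$ geometrically constant and $\mathcal H_1$ without geometric invariants. The trace on $\mathcal H_0$ does not depend on $s$, and the trace on $\mathcal H_1$ has bounded mean. So the latter has bounded mean square. On the other hand, by the trace formula, this mean square equals
$$q\cdot\Tr\big(\mathrm{Fr}\,|\,\mathrm{End}_{\mathrm{geom}}(\mathcal H_1)\big)+O(q^{1/2}).$$
The eigenvalues here have absolute value one, so this is unbounded over the extensions of $\F_q$ unless $\mathcal H_1=0$. Thus $\mathcal H$ is geometrically constant in large characteristic, hence also over $\Omega$. In characteristic zero, an abelian scheme with trivial monodromy is constant \cite[\S4]{Hodge2}.
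\end{proof}

By (i), the pull-back to $X\times P$ of any irreducible variety over $J_0$, or over $G_0$, is irreducible of the expected dimension.

\vskip2mm
\noindent {\bf 3. Cameral covers and walls.} Let $T$ be the abstract Cartan torus of $G$, with root system $\Phi$ and Weyl group $W$. It is defined over $k$ and splits over $\ell$. Let $\widetilde G_0$ be the variety of pairs consisting of an element of $G_0$ and a Borel subgroup containing it. The natural map $\widetilde G_0\to T_\ell$ is smooth with irreducible fibers. Over the set $G_0^{\mathrm{reg}}$ of regular elements, whose complement has codimension three, $\widetilde G_0$ is the finite cover $G_0^{\mathrm{reg}}\times_{T/W}T$ (see \cite{St}).

Let $Z$ be the pull-back of this finite cover to $(X\times P)_\ell$. This is the \emph{cameral cover}. It is a Galois cover of an open subset of $X\times P$, with group
$$\Delta=W\rtimes\Ga(\ell/k).$$
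We put $d=|\Delta|$; this is an even number. The stabilizer of a geometric point of $Z$ with image $t\in T$ is generated by the reflections $s_\alpha$ such that $\alpha(t)=1$.

A \emph{wall} is a geometric component of a subvariety of $T$ on which a root $\alpha$ is equal to a given root of unity. It has an equation $u=\zeta$, where $u$ is the primitive character on the ray of $\alpha$ and $\zeta$ is a root of unity. It is a \emph{discriminant wall} if $\alpha=1$ on it. An \emph{edge} is a component of the intersection of two distinct walls.

Let $C$ be $T$, a wall or an edge, and let $c\leqslant2$ be its codimension. We write $\overline Z_C$ for the pre-image of $C$ in $Z$, taken over the field of definition of $C$ over $\ell$. We write $Z_C\subset\overline Z_C$ for the open subset where the projection to $P$ is smooth of relative dimension $e-c$. Every component of a fiber of $\overline Z_C\to P$ has dimension $\geqslant e-c$. Apply Proposition \ref{P:geom}(ii) to the variety of all jets over the pre-image of $C$ in $G_0^{\mathrm{reg}}\times_{T/W}T$, and to its open subset of transversal jets. We find that, outside a subset of $P$ of codimension $\geqslant e-c$, the fiber $\overline Z_{C,s}$ is geometrically irreducible and $Z_{C,s}$ is nonempty. For $c\leqslant1$ this codimension is at least two, and Proposition \ref{P:geom}(iii) applies to $Z_C$.

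For a simple root $\alpha$, let $\Sigma_\alpha\subset G_0$ consist of the conjugates of those $t\in(\ker\alpha)^\circ$ that satisfy $\beta(t)\neq1$ for all roots $\beta\neq\pm\alpha$. It is irreducible of codimension three. We will need points $s\in P(k)$ with the following two properties.

\vskip1mm
\noindent (O1) For every $C$ as above, $\overline Z_{C,s}$ is geometrically irreducible and $Z_{C,s}\neq\varnothing$.

\vskip1mm
\noindent (O2) For every simple root $\alpha$, there is a point $x\in X(\bar k)$ at which $\gamma_s$ meets $\Sigma_\alpha$ transversally and such that $\gamma\colon(X\times P)_\ell\to G_0$ is smooth at $(x,s)$. Moreover, for $\beta\neq\pm\alpha$ and $z\in\bar\Q^\times$, the condition $\beta(t)=z$ defines a subset of $\gamma_s^{-1}(\Sigma_\alpha)$ of dimension $<e-3$.

\vskip1mm
Each individual condition in these lists holds on a dense open subset of $P$. For (O1) we have just seen this. For (O2), note that $\gamma^{-1}(\Sigma_\alpha)$ is irreducible. It contains transversal points because $e\geqslant3$, and points where $\gamma$ is smooth because $\gamma$ is smooth at $(x,1)$ for general $x$. The transversal locus is smooth over $P$, so it dominates $P$. The bound on the dimension follows from Proposition \ref{P:geom}(i). The same arguments apply to arbitrary translates of walls and edges by points of $T(\bar\Q)$. So the exceptional subsets of $P$ lie in finitely many algebraic families of nowhere dense subsets, with parameters in $\bar\Q$.

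\section{Specialization of divisor classes}\label{S:spec}

\noindent {\bf 1. Good points.} Let $E\supset\ell$ be a field and $V\to P_E$ a smooth morphism. We call $s\in P(k)$ \emph{good} for $V$ if $V_s$ is geometrically integral, the restriction $\Pic V\to\Pic V_s$ is bijective, and the sequence
$$0\to X^*(P)\to\mathcal O(V)^\times\to\mathcal O(V_s)^\times\to1$$
is exact, where the first map is $\chi\mapsto\chi/\chi(s)$. Clearly, $s$ remains good if we remove from $V$ a principal prime divisor whose restriction to $V_s$ is a prime divisor.

\begin{thm}\label{T:spec}
For every $M\geqslant1$ there exist an isogeny $\nu$ of $P$ and a point $s_0\in P(k)$ whose coordinates are powers of $a$, with the following properties. The point $\nu(s_0^M)$ satisfies {\rm (O1)} and {\rm (O2)}. Whenever $M=M_1M_2$ and $C$ is $T$ or a wall, the point $s_0^{M_2}$ is good for $[M_1]^*\nu^*Z_C$.
\end{thm}

It is essential that one point serves all the infinitely many walls. We will use the theorem through the following lemma.

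\begin{lemma}\label{L:coh}
Let $Y$ be a smooth $P$-scheme, and let $V\to Y$ be an \'etale Galois cover whose group $D$ has order dividing $d$. Suppose that $s=s_1^d$, with $s_1\in P(k)$, is good for $V$. We identify $Y_s$ with the fiber of $[d]^*Y$ over $s_1$.

{\rm (i)} If $T'$ is a $Y$-torus split by $V$, then every class in $H^1(Y_s,T')$ extends to $[d]^*Y$.

{\rm (ii)} A class in $\Br(Y)$ that vanishes on $V$ and on $Y_s$ vanishes on $[d]^*Y$.

{\rm (iii)} A class in $H^1(Y,\Z/2)$ that vanishes on $Y_s$ vanishes on $[d]^*Y$.
\end{lemma}
\begin{proof}
Consider the complex of $D$-modules $\mathcal C(V)=\tau_{\leqslant1}R\Gamma(V,\Gm)$. By the Hochschild--Serre spectral sequence,
$$H^1(Y,T')=H^1(D,X_*(T')\otimes\mathcal C(V)),\qquad\ker(\Br Y\to\Br V)=H^2(D,\mathcal C(V)).$$
Since $s$ is good, we have a distinguished triangle $X^*(P)\to\mathcal C(V)\to\mathcal C(V_s)$. So the obstruction in (i) lies in $H^2(D,X_*(T')\otimes X^*(P))$, and the class in (ii) comes from $H^2(D,X^*(P))$. Pulling back by $[d]$ multiplies $X^*(P)$ by $d$, which annihilates both groups.

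In (iii), the class is represented on $V$ by a unit that is a square on $V_s$, hence by an element of $X^*(P)$. So its pull-back to $[d]^*Y$ comes from $\mathrm{Hom}(D,\Z/2)$. This group injects into $H^1(Y_s,\Z/2)$ because $V_s$ is connected.
\end{proof}

\vskip1mm
\noindent {\bf 2. Specializing one factor.} In this subsection, $B$ is a smooth geometrically integral variety over a number field $k_0\subset\C$, $T_0$ is a split torus, and $t\colon B\to T_0$ is a \emph{dominant} morphism.

\begin{lemma}\label{L:avoid}
Given an algebraic family of nowhere dense subsets of $(B\times T_0)_\C$, for all large $n$ the graph of $t^n$ lies in the closure of none of them.
\end{lemma}
\begin{proof}
Each subset satisfies a nontrivial equation $\sum f_\chi\chi=0$, where $\chi$ runs through a fixed finite set of characters and the $f_\chi$ lie in a fixed finite-dimensional subspace of $\C(B)$. Choose a discrete valuation $v$ of $\C(B)/\C$ for which the numbers $v(\chi(t))$ are distinct. It takes finitely many values on this subspace. So for large $n$, the nonzero terms of $\sum f_\chi\chi(t)^n$ have distinct valuations.
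\end{proof}

\begin{prop}\label{P:step}
Let $U\subset B\times T_0$ be a dense open subset, $V\to U$ a smooth projective morphism with geometrically connected fibers of positive dimension, and $I\to U$ a finite \'etale cover. Assume that

{\rm (a)} $\Pic^0_{V/U}$ is the pull-back of an abelian scheme $A$ over $B$;

{\rm (b)} at each prime divisor of $T_{0,k_0(B)}$, the generic fiber of $V$ has a smooth birational model with geometrically integral closed fiber.

\noindent Then there exist $N_0,n_0$ with the following property. Let $N_0\mid N\mid n$ and $n\geqslant n_0$. Let $E$ be the function field of a connected finite \'etale cover of $B$, let $\eta$ be the generic point of $T_{0,E}$, and put $\sigma=t^{n/N}$. Then, after pulling $V$ and $I$ back by $[N]$, the specialization $\Pic V_\eta\to\Pic V_\sigma$ is defined and bijective, and the connected components of $I_\eta$ specialize to those of $I_\sigma$.
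\end{prop}
\begin{proof}
Shrinking $U$, choose a smooth relative curve in $V$ that is a complete intersection of hyperplane sections. Let $h$ be its degree. For a line bundle $L$, restrict $L^{h}\otimes\mathcal O(-\deg L)$ to the curve and map the Jacobian to the Albanese variety of $V$. This gives a homomorphism $\theta\colon\Pic_{V/U}\to A^\vee$ whose restriction to $A$ is an isogeny. The kernel $\Theta$ of that isogeny comes from a finite \'etale group over $B$. Shrinking $B$, we may assume that $U(\C)\to B(\C)$ is a topological fibration. Below, fundamental groups are those of the spaces of complex points.

\vskip1mm
\noindent {\it Choice of loops.} As $t$ is dominant, there is $b_0\in B(\C)$ at which $t$ is a submersion and such that $t_0=t(b_0)$ lies in the maximal compact subgroup of $T_0(\C)$. Put
$$\Pi=\pi_1(U_{b_0}),\qquad\Pi_0=\ker(\Pi\to\pi_1(T_0)).$$
Let $\Lambda$ be the direct sum of $H^2(-,\Z)$ of a fiber of $V$ and the free abelian group on a fiber of $I$. The group $\pi_1(T_0)$ acts on $\Lambda^{\Pi_0}$ through a finite quotient. Indeed, the rational representation is semi-simple \cite[\S4.2]{Hodge2}, and the standard generators are local monodromies, hence quasi-unipotent. Let $N_1$ be the exponent of this quotient, and let $\Pi_1\subset\Pi$ be the pre-image of $N_1\pi_1(T_0)$. Choose finitely many loops $c_i\in\Pi_0$ that have the same invariants on $\Lambda$ as $\Pi_0$ and generate the image of $\Pi_0$ in $\Pi_1^{\mathrm{ab}}$. We put $N_0=N_1|\Theta|h$.

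\vskip1mm
\noindent {\it For large $n$, the graph of $t^n$ carries these loops.} Choose a holomorphic map $z\mapsto b(z)$ from a neighborhood of $0$ in $\Lie T_0$ to $B$, with $b(0)=b_0$ and $t(b(z))=t_0\exp z$. The $c_i$ are contractible in $T_0$, so we can write $c_i=t_0^n\exp w_i$ for loops $w_i$ in $\Lie T_0$ with a common base point. Since $t_0^n$ stays in a compact set, the $w_i$ can be taken bounded independently of $n$. The graph of $t^n$ over the loop $b(w_i/n)$ is the loop
$$\big(b(w_i/n),\ c_i\big).$$
For large $n$, this bouquet lies in $U$ and is homotopic there to the bouquet $(b_0,c_i)$. This determines $n_0$. The construction is local on $B$, so it lifts to every finite \'etale cover. We may therefore assume that $E=k_0(B)$.

\vskip1mm
\noindent {\it Invariants.} Let $U'=[N]^{-1}U$, and let $B'\subset B$ be the dense open subset over which $\sigma$ lands in $U'$. The group $\pi_1(U')$ is generated by the fundamental group of a fiber and by $\sigma_*\pi_1(B')$. An element of $\Lambda$ fixed by $\sigma_*\pi_1(B')$ is fixed by the $c_i$, hence by $\Pi_1$, hence by $\pi_1(U')$. Since $\sigma$ is defined over $k_0$, this proves the assertion about $I$.

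\vskip1mm
\noindent {\it Surjectivity.} Let $L\in\Pic V_\sigma$, and first take $N=N_1$. By the previous step, $c_1(L)$ is invariant under $\pi_1(U')$. By the theorem of the fixed part \cite[\S4.1]{Hodge2}, it has type $(1,1)$ on every fiber. So the component of the Picard scheme containing $L$ is an $A$-torsor over $U'$. The point $\theta(L)\in A^\vee(E)$ extends to a section over $B$. The pre-image of this section in our component is a $\Theta$-torsor over $U'$, and $L$ trivializes it along $\sigma$. Its monodromy $\Pi_1\to\Theta_{b_0}$ is thus trivial on the $c_i$, hence on $\Pi_0$.

Now take $N=N_1|\Theta|$. The monodromy along the fibers becomes trivial, so $L$ extends to a unique section of the $\Theta$-torsor over $U'$. By uniqueness, it is defined over $k_0$. The obstruction to representing this section of the Picard scheme by a line bundle is a class in $\Br(U'_E)$. It is killed by $h$, and it vanishes at $\sigma$ and over the function field of $V$. By (b), it is unramified on $T_{0,E}$. After a further pull-back by $[h]$, it is unramified on the affine space containing $T_{0,E}$. It is then constant, hence zero. Thus $L$ lifts when $N_0\mid N$.

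\vskip1mm
\noindent {\it Injectivity.} A class with trivial specialization has trivial Chern class, so it lies in $A(E(T_0))=A(E)$. It is therefore trivial.
\end{proof}

\begin{lemma}\label{L:unif}
Suppose that the data $U,V,I,A$ of Proposition \ref{P:step}, satisfying {\rm (a)}, depend algebraically over $k_0$ on a parameter in a dense open subset of $\Gm$. Then the same $N_0$ and $n_0$ can be used for all values of the parameter that are roots of unity and for which {\rm (b)} holds.
\end{lemma}
\begin{proof}
Carry out the preliminary shrinking over $B\times\Gm$. Outside a finite set $\Xi$ of parameters, the topological data are then locally trivial, and $N_0$ is constant. For a parameter $u_0\notin\Xi$, the point $b_0$, the loops $c_i$ and the bound $n_0$ chosen above also work in a neighborhood of $u_0$. So one $n_0$ works on the part of the unit circle at distance $\geqslant\varepsilon$ from $\Xi$.

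The $k_0$-conjugates of a root of unity make up a proportion $\geqslant[k_0:\Q]^{-1}$ of its $\Q$-conjugates, and the latter become equidistributed as the order grows. Hence, for small $\varepsilon$, all but finitely many roots of unity have a $k_0$-conjugate in this compact set. The conclusion of the proposition is invariant under conjugation. The remaining finitely many values are treated one at a time.
\end{proof}

\vskip1mm
\noindent {\bf 3. Proof of Theorem \ref{T:spec}.} Let $B$ be a smooth variety with function field $\ell$, geometrically integral over a number field. Identify $S_\ell$ with a split torus $T_0$. After shrinking $B$, the point $a$ defines a morphism $t\colon B\to T_0$, which is dominant by the choice of $a$.

For $C$ equal to $T$ or to a wall, choose a smooth projective compactification $V$ of $Z_C$ over a dense open subset of $B\times T_0^m$, with a relative normal crossings divisor as boundary. Let $I$ be the scheme of components of the boundary. For the walls $u=\zeta$, we do this with $\zeta$ replaced by an indeterminate, and treat the finitely many values that are left out separately. There are finitely many characters $u$.

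We choose integers $N_i$ and $n_i$ for $i=m,m-1,\dots,1$ in turn. At step $i$, the coordinates with index $j>i$ have been specialized to $t^{n_j}$. Apply Proposition \ref{P:step} and Lemma \ref{L:unif} to the $i$th coordinate, over a dense open subset of the base $B\times T_0^{i-1}$. Condition (a) follows from Proposition \ref{P:geom}(iii). Indeed, constancy descends to the field of definition by Chow's trace, and it is inherited by specializations. Condition (b) holds as long as the locus of fibers that are not geometrically integral has codimension $\geqslant2$. This is true at the start.

Let $N_i$ be the resulting $N_0$, and let $n_i$ be a large multiple of $MN_i$. By Lemma \ref{L:avoid}, we can ensure for all $C$ at once that the new slice meets the open set where $V$ is defined, that the above locus still has codimension $\geqslant2$ in it, and that the slice lies in none of the exceptional subsets for (O1) and (O2).

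Put $\nu=(N_i)$ and $s_0=(a^{n_i/MN_i})$. Adjoining roots of the first $i-1$ coordinates gives an \'etale cover of the base used at step $i$. So the specializations can be composed. We conclude that for the pull-back by $M_1\nu$ and the point $s=s_0^{M_2}$, the generic fiber of $V$ and the fiber $V_s$ have the same Picard group and the same prime boundary divisors. Hence the corresponding fibers of $Z_C$ have the same Picard group and the same group of units modulo constants.

Finally, the fibers of $Z_C$ over the prime divisors of $P$ are integral, and these divisors are principal. So the Picard group of the total space is that of the generic fiber. Likewise, its units modulo those of $P$ are the units of the generic fiber modulo constants. Thus $s$ is good. \hfill$\Box$

\section{Realizations of a torus}\label{S:local}

\noindent {\bf 1. Definitions.} Let $U$ be a normal $\Q$-scheme, and let $T'$ be a $U$-torus whose characters are generated by a given monodromy-invariant root system $\Phi'$. A \emph{realization} of $T'$ is an adjoint semi-simple $U$-group together with an embedding of $T'$ as a maximal torus with root system $\Phi'$. Any two realizations are isomorphic \'etale-locally, and their automorphism group is $T'$. So two realizations $o,o'$ have a difference $o-o'\in H^1(U,T')$, and every class can be added to $o$ by twisting.

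If $\varphi\in\Lie T'$ has invertible root values, Kostant's section \cite{Kos} gives a realization $o_\varphi$ in the quasi-split group with the given action on the Dynkin diagram.

Over a cover that splits $T'$, the root spaces of a realization are line bundles $L_{\alpha'}$. Their classes depend additively on $\alpha'\in\Phi'$, and twisting by $\xi$ multiplies $L_{\alpha'}$ by $\alpha'(\xi)$. Wherever the pair $\pm\alpha'$ is defined, the corresponding simply connected group of rank one is $\mathrm{SL}_{1,Q}$ for a quaternion algebra $Q=Q_{\alpha'}$. This algebra is split by any cover that splits $T'$.

Let $A$ be a regular local $\Q$-algebra, $w$ a regular parameter, and $T'$ a torus over $A[1/w]$, with inertia group $I$. There is a residue map
$$\partial\colon H^1(A[1/w],T')\longrightarrow H^1(A/w,X_*(T')_I),$$
compatible with homomorphisms of such rings that take $w$ to a regular parameter. Indeed, over a strict henselization $T'$ is split by a root of $w$. So its $H^1$ vanishes there, and its group of points modulo the maximal divisible subgroup is $X_*(T')_I$.

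\vskip2mm
\noindent {\bf 2. Codimension one.} Let $R=\kappa[[w]]$ with $\mathrm{char}\,\kappa=0$, and let $L=\kappa((w))$. Let $T'$ be an $L$-torus as above. We assume either that $T'$ is unramified, or that inertia acts through a single reflection $s_{\alpha'}$. We call $\varphi\in\Lie T'$ \emph{adapted} if its root values are units, except that in the second case $\pm\alpha'(\varphi)$ have valuation $1/2$. A realization is \emph{integral} if its group has a semi-simple model over $R$ whose Lie algebra contains an adapted element. In particular, its group has good reduction. In the unramified case, this just means that the realization extends to $R$.

\begin{lemma}\label{L:int}
Let $\mathcal J$ be the connected N\'eron model of $T'$, and let $\varphi$ be adapted. Then $o$ is integral if and only if $o-o_\varphi$ comes from $H^1(R,\mathcal J)$, and this holds if and only if $\partial(o-o_\varphi)=0$.
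\end{lemma}
\begin{proof}
An adapted element of the Lie algebra of a model has regular reduction, since its discriminant vanishes to order at most one. Its centralizer is smooth, and has connected fibers because the group is adjoint. It is an open subgroup of the group of Weyl-invariants in the Weil restriction of the split torus from the cameral cover \cite[\S2.4]{Ngo}. As that cover is regular, the centralizer is $\mathcal J$, by \cite{Ed}. Its Lie algebra consists of all elements with integral root values, so it contains $\varphi$.

Regular sections with the same invariants are \'etale-locally conjugate. So the integral realizations are exactly the twists of $o_\varphi$ by $\mathcal J$-torsors. The last assertion follows from the exact sequence
$$0\to\mathcal J(R^{\mathrm{ur}})\to T'(L^{\mathrm{ur}})\to X_*(T')_I\to0$$
and the vanishing of $H^1(L^{\mathrm{ur}},T')$.
\end{proof}

\begin{lemma}\label{L:rank1}
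Let $H'$ be an adjoint semi-simple $R$-group, let $o$ be a realization of $T'$ in $H'_L$, and let $h\in T'(L)\cap H'(R)$ be regular semi-simple. Suppose that $\pm\alpha'$ are the only roots whose values at $h$ reduce to $1$, and that these values do.

{\rm (i)} If $T'$ is unramified, then either $o$ is integral, or $Q_{\alpha'}$ is split and $\partial(o-o_\varphi)$ comes from $H^1(\kappa,\Z\alpha'^\vee)$ for adapted $\varphi$.

{\rm (ii)} If inertia acts through $s_{\alpha'}$ and $\alpha'(h)-1$ has valuation $1/2$, then $o$ is integral and $Q_{\alpha'}$ is split.
\end{lemma}
\begin{proof}
The group $H'$ comes from $\kappa$. Let $M$ be the connected centralizer of the semi-simple part of the reduction $\bar h$. It has semi-simple rank one. The conjugation map $H'\times M\to H'$ is smooth at $(1,\bar h)$, so we may assume that $h\in M(R)$. Then $T'\subset M_L$. Write $M^{\mathrm{ad}}=\mathrm{PGL}_{1,Q}$ with $Q$ defined over $\kappa$. The torus $T'$ corresponds to a quadratic \'etale subalgebra $E\subset Q_L$.

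(i) Here $E$ is unramified. If $Q$ is a division algebra, the ring of integers of $E$ lies in the unique maximal order $Q_R$, so $o$ extends to $R$. If $Q$ is split, then $T'$ is conjugate under $M^{\mathrm{ad}}(L)$ to a torus that extends to a maximal torus of $M_R$. Lifting the conjugating element to $\mathrm{SL}_2(\bar L)$, we see that $o$ differs from an integral realization by a class coming from the torus with cocharacter group $\Z\alpha'^\vee$.

(ii) The image of $h$ in $M^{\mathrm{ad}}(R)$ is topologically unipotent. Its logarithm, plus a general element of the center of $\Lie M$, is adapted. Finally, $E$ is ramified, so $Q$ is not a division algebra.
\end{proof}

\vskip1mm
\noindent {\bf 3. Codimension three.} The next observation is what gives uniqueness in Theorem \ref{T:main}.

\begin{lemma}\label{L:node}
Let $\mathcal O=\bar k[[x_1,\dots,x_e]]$, and let $\psi,\psi'\in\mathfrak{sl}_2(\mathcal O)$ have the same determinant. Assume that the three coordinates of $\psi$ form part of a regular system of parameters. Put $\mathcal O'=\mathcal O[\mu]/(\mu^2+\det\psi)$. Then $\ker(\psi-\mu)$ generates the class group $\mathrm{Cl}(\mathcal O')\simeq\Z$, and the class of $\ker(\psi'-\mu)$ is $0$ or $\pm1$.
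\end{lemma}
\begin{proof}
The first assertion is the usual description of the class group of the cone $xy=\mu^2-z^2$. If $\psi'$ does not vanish at the closed point, then $\psi'-\mu$ has constant rank one and its kernel is free. Otherwise, since the quadratic part of $\det\psi'$ has rank three, the coordinates of $\psi'$ form part of a regular system of parameters. Then the first assertion applies to $\psi'$.
\end{proof}

\vskip1mm
\noindent {\bf 4. Near the identity.} Let $R=K[[x_1,\dots,x_n]]$, and let $g\colon\Spec R\to G$ be a formally smooth map sending the closed point to $1$. Its cameral cover is the spectrum of a complete normal local ring $\widetilde R$ with residue field $K\ell$, on which $\Delta$ acts. Let $\Phi'=\{\alpha'=m_\alpha\alpha\}\subset X^*(T)$ be a $\Delta$-invariant root system, with all $m_\alpha>0$. The lattice $\Z\Phi'$ defines a torus $T'$ over the regular semi-simple locus of $g$.

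The pull-back $\widetilde Y$ of $\widetilde G_0$ is a small resolution of $\Spec\widetilde R$. Its closed fiber is the flag variety $\mathcal B$. By means of the logarithm, the formal neighborhood of $\mathcal B$ is that of the zero section in the bundle of Borel subalgebras, times an affine space. The higher cohomology of the structure sheaf of this bundle vanishes, by the Grauert--Riemenschneider theorem. Hence restriction gives an injection
$$\mathrm{Cl}(\widetilde R)=\Pic\widetilde Y\hookrightarrow\Pic\mathcal B=X^*(T).$$
We normalize it so that the root bundle of $G$ for $\alpha$ goes to $\alpha$. It is $W$-equivariant, because $W$ permutes these root bundles and they generate a subgroup of finite index. The components of the ramification divisor are principal. So the bundles $L_{\alpha'}$ of a realization $o$ of $T'$ define a $W$-equivariant homomorphism $\Z\Phi'\to X^*(T)$. By Schur's lemma, it is multiplication by a rational number, which we denote by $c(o)$.

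\begin{prop}\label{P:class}
Let $o_1,o_2$ be realizations of $T'$ that are integral along every component of the discriminant. If $c(o_1)=c(o_2)$, then they are isomorphic over the fraction field of $R$.
\end{prop}
\begin{proof}
The torsor $o_1-o_2$ pulls back to a $\Delta$-equivariant torsor $\mathcal T$ under the split torus $T'$. By Lemma \ref{L:int}, it extends equivariantly to the complement of a subset of codimension two in $\Spec\widetilde R$. Sections of $\mathcal J$ satisfy $\alpha'=1$ along the divisor $Y_\alpha$ fixed by $s_\alpha$. So the line bundle $\alpha'(\mathcal T)$ has a canonical trivialization at the generic point of $Y_\alpha$.

Since $c(o_1)=c(o_2)$, the torsor $\mathcal T$ is trivial. Its sections form a torsor under $T'(\widetilde R)=T'(K\ell)\times\mathsf D$, where the kernel of reduction $\mathsf D$ is uniquely divisible. For a section $\sigma$, the above trivialization turns $\alpha'(\sigma)$ into a rational function $f_\alpha(\sigma)$ on $Y_\alpha$. Comparing $\sigma$ with a local section of the $\mathcal J$-torsor, we get
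\begin{equation}\label{E:wall}
\sigma/s_\alpha\sigma=\alpha'^\vee(f_\alpha(\sigma))\quad\text{on }Y_\alpha.
\end{equation}
So $f_\alpha(\sigma)^2$ is a unit. As $Y_\alpha$ is normal, $f_\alpha(\sigma)$ is a unit too.

The simple roots form a basis of $\Z\Phi'$. Hence the sections such that $f_\alpha(\sigma)$ reduces to $1$ for all simple $\alpha$ form a $\mathsf D$-torsor. This set is stable under $\Ga(\ell/k)$, and by (\ref{E:wall}) it is stable under the simple reflections. Since $H^1(\Delta,\mathsf D)=0$, it contains a $\Delta$-invariant section. This section trivializes $o_1-o_2$ generically.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Apply Theorem \ref{T:spec} with $M=d^6$. Replace the family $\gamma$ by its pull-back under $\nu$, and put $s=s_0^{d^6}$. We will pull back by $[d]$ three more times, each time replacing $s$ by its $d$th root among the powers of $s_0$ and keeping the notation. The element $\gamma_s\in\Gamma$ does not change. Before each of these steps, $s$ is good for all the $Z_C$ in Theorem \ref{T:spec}.

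\vskip2mm
\noindent {\bf 1. Spreading out the torus.} By (O1), the cameral cover of $\gamma_s$ is irreducible. So the Galois group of $K$ acts on the characters of its centralizer through the whole group $\Delta$, hence irreducibly over $\Q$. The eigenvalues of $\gamma_s$ are nonconstant, so $\chi\mapsto\chi(\gamma_s)$ embeds $X^*(T)$ into $\bar K^\times$.

Let $h\in\Gamma_2$ be weakly commensurable to the image of $\gamma_s$, and let $T'\subset H_K$ be a maximal $K$-torus containing $h$. The groups of character values at $\gamma_s$ and at $h$ are Galois-stable and meet nontrivially. By irreducibility, their intersection has rank $r$. So, after replacing $h$ by a power, we get a Galois-equivariant embedding $X^*(T')\subset X^*(T)$ under which $\chi(h)=\chi(\gamma_s)$.

Let $\Phi'$ be the root system of $H$. Every reflection $s_\alpha$ generates an inertia group of the cameral cover over a divisor of $X$. As $H$ is a semi-simple group scheme over $X$, this inertia acts trivially on its Dynkin diagram. Thus $W\subset W(\Phi')$. These groups have the same order by \cite[Theorem 1]{PR}, so they coincide. Therefore
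$$\Phi'=\{\alpha'=m_\alpha\alpha\ |\ \alpha\in\Phi\}$$
for positive integers $m_\alpha$ that depend only on the length of $\alpha$. Passing to a further power of $h$, we may assume that the weight lattice of $\Phi'$ lies in $X^*(T)$.

Let $\mathscr W$ be the finite set of walls on which some $\alpha'$ equals $1$. It includes the discriminant walls. Let $U\subset X\times P$ be the open subset where all $\alpha'(\gamma)\neq1$. Its pre-image $\widetilde U\subset Z$ is an \'etale $\Delta$-cover, and the lattice $\Z\Phi'$ defines a torus $T'$ over $U$. The connected centralizer of $h$ gives a realization $o_s$ of $T'$ in $H$ over $U_s$.

There is at least one realization of $T'$ over $U$. If all the $m_\alpha$ are equal, we take the torus of $\gamma$ in the adjoint group of $G$. Otherwise $G$ is not simply laced, hence is an inner form. We then map $U$ to $T/W$, and from there to the quotient by $W$ of the simply connected torus of type $\Phi'$. Steinberg's section \cite{St} gives the required realization.

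By (O1) and Proposition \ref{P:geom}(i), $\widetilde U$ is obtained from $Z_T$ by removing principal prime divisors that remain prime over $s$. So $s$ is good for $\widetilde U$. By Lemma \ref{L:coh}(i), after the first pull-back by $[d]$, the realization $o_s$ extends to a realization $o$ over $U$. Let $\mathscr H$ be its group. Then $\mathscr H$ restricts to $H$ over $U_s$.

\vskip2mm
\noindent {\bf 2. Good reduction.}

\begin{prop}\label{P:good}
After two more pull-backs by $[d]$, the group $\mathscr H$ has good reduction at every prime divisor of $P_K$.
\end{prop}
\begin{proof}
We only need to consider the divisor $\mathcal D\subset X\times P$ that is the image of $Z_C$ for a wall $C\in\mathscr W$. Let $\alpha$ be the corresponding root and $u=\zeta$ an equation of $C$. Let $D$ be the stabilizer of $C$ in the Galois group of $Z_{\ell(\zeta)}$ over $X\times P$. An element of $D$ that acts trivially on $Z$ fixes $u$, hence fixes $\zeta$. So $D$ embeds into $\Delta$. It preserves $\pm\alpha$. Its inertia subgroup $I$ is $\langle s_\alpha\rangle$ if $C$ is a discriminant wall, and is trivial otherwise.

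By (O1), $\mathcal D$ meets $X\times\{s\}$ in a prime divisor $\mathcal D_s$, transversally at the generic point of $\mathcal D_s$. The divisors $\mathcal D$ and $\mathcal D_s$ have the same decomposition group $D$ and the same inertia group $I$. Furthermore, Lemma \ref{L:rank1} applies to $h$ at $\mathcal D_s$.

Let $A$ be the local ring of $X\times P$ at the generic point of $\mathcal D_s$, and let $w\in A$ be an equation of $\mathcal D$. Lift an element adapted at $\mathcal D_s$ to an element $\varphi\in\Lie T'$ with root values integral over $A$. It is adapted at $\mathcal D$ as well. Put
$$\rho=\partial(o-o_\varphi)\in H^1(A/w,X_*(T')_I).$$
For a torsion-free $D/I$-lattice, the groups $H^1$ of $A/w$, of its residue field and of its fraction field all equal $H^1$ of $D/I$. So, modulo torsion in the coefficients, $\rho$ can be computed at $\mathcal D_s$.

We claim that \emph{if $Q=Q_{\alpha'}$ splits over the completion at $\mathcal D_s$, then after two pull-backs by $[d]$ it splits over the completion at $\mathcal D$.} Let $V$ be the complement in $Z_C$ of the other walls of $\mathscr W$. By (O1) and Proposition \ref{P:geom}(i) for edges, the divisors removed are principal and prime, and remain prime over $s$. So $s$ is good for $V$. The quotient $Y=V/D$ is a smooth divisor in the smooth locus of $Z_{\ell(\zeta)}/D$. The cover $V\to Y$ is \'etale with group $D/I$, and $Q$ is defined on a punctured neighborhood of $Y$.

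The residue of $Q$ lies in $H^1(Y,\Z/2)$ and vanishes on $Y_s$. By Lemma \ref{L:coh}(iii), it vanishes after one pull-back. Then, by purity, the class of $Q$ extends across $Y$. Its restriction to $Y$ vanishes on $V$, since the cameral cover splits $Q$. It also vanishes on the smooth integral scheme $Y_s$. By Lemma \ref{L:coh}(ii), it vanishes after a second pull-back. This proves the claim.

\vskip1mm
\noindent {\it Case 1: $C$ is not a discriminant wall.} If $o_s$ is integral at $\mathcal D_s$, then $\rho=0$ and $o$ is integral at $\mathcal D$. Otherwise, by Lemma \ref{L:rank1}(i) and the claim, $\rho$ comes from a class $\rho_0\in H^1(D,\Z\alpha'^\vee)$, and $Q$ splits over the completion $L$ at $\mathcal D$. Subtracting the image of $\rho_0\cup w$ makes $o_L$ integral. This class comes from a torus of $\mathrm{SL}_{1,Q}\simeq\mathrm{SL}_2$. Since $H^1(L,\mathrm{SL}_2)=1$, twisting by it does not change $\mathscr H_L$. So $\mathscr H$ has good reduction at $\mathcal D$.

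\vskip1mm
\noindent {\it Case 2: $C$ is a discriminant wall.} By Lemma \ref{L:rank1}(ii), $\rho$ vanishes at $\mathcal D_s$ and $Q$ splits there. We have $X_*(T')_I=X_*(T')/\Z\alpha'^\vee$. If this group is torsion-free, then $\rho=0$. Otherwise it is the direct sum of a lattice and $\Z/2$, where the second projection is $\alpha'$ modulo $2$. The first component of $\rho$ vanishes as before. The second is the difference between the residues of the quaternion algebras of $o$ and $o_\varphi$. The former residue vanishes by the claim, and the latter vanishes because $o_\varphi$ is integral. So $o$ is integral at $\mathcal D$.
\end{proof}

Note that we have also shown that $o$ is integral along the discriminant.

\vskip2mm
\noindent {\bf 3. The group $\mathscr H$ is generically constant.} At this point $s=s_0^{d^3}$. Choose a surjection $p\colon P'\to P$ from a quasi-trivial $k$-torus split by $\ell$, whose kernel is a torus. The $H^1$ of the kernel is killed by $d$, so $s_0^d=p(s')$ for some $s'\in P'(k)$. Pull $\mathscr H$ back to $P'_K$ by $p\circ[d^2]$. Its fiber at $s'$ is $H_K$.

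The torus $P'_K$ is open in an affine space $\mathbb A$, and $[d]$ has ramification index $d$ along each boundary divisor. One application of $[d]$ makes $T'$ unramified there. A second one kills the residue of $o-o_\varphi$, which is annihilated by $d$. With Proposition \ref{P:good}, this shows that $\mathscr H$ has good reduction at all prime divisors of $\mathbb A$. So it extends to the complement of a closed subset of codimension two that does not contain $s'$.

The generic line through $s'$ avoids this subset. By the theorem of Raghunathan and Ramanathan \cite{RagRam}, a semi-simple group scheme over the affine line in characteristic zero is constant. Hence
\begin{equation}\label{E:const}
\mathscr H_{K(P')}\simeq H_{K(P')}.
\end{equation}

\vskip1mm
\noindent {\bf 4. Computing the invariant.} Let $R$ be the completed local ring of $P'_K$ at $1$. By Lemma \ref{L:dom}, $\gamma$ induces a formally smooth map $\Spec R\to G$. So we are in the situation of \S\ref{S:local}.4, and the number $c=c(o)$ is defined.

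\begin{prop}\label{P:c}
For every simple root $\alpha$ we have $cm_\alpha\in\{0,1,-1\}$.
\end{prop}
\begin{proof}
We work over $\bar k$. Let $O\subset X\times P$ be the open subset where the map $\gamma$ to $G_0$ is smooth, and put $\widetilde O=O\times_{G_0}\widetilde G_0$. This is a smooth variety. By Proposition \ref{P:geom}(i), the nonempty pre-images of walls in it are principal prime divisors. So $L_{\alpha'}$ extends to a line bundle on $\widetilde O$, uniquely up to isomorphism.

Consider the pairs $(g,\mathsf P)$, where $\mathsf P\subset G_0$ is a parabolic subgroup of semi-simple rank one and type $\alpha$, and $g$ lies in the radical of $\mathsf P$. The Borel subgroups of $\mathsf P$ form a projective line in the fiber of $\widetilde G_0$ over $g$. These pairs form an irreducible variety, and so does its pull-back to $O$, again by Proposition \ref{P:geom}(i). Thus $L_{\alpha'}$ has the same degree on all the corresponding lines in $\widetilde O$. Over the points $(x,1)$, this degree is
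$$\pm\langle c\alpha',\alpha^\vee\rangle=\pm2cm_\alpha.$$

Now use (O2) to choose $(x,s)\in O$ such that $\gamma_s$ meets $\Sigma_\alpha$ transversally at $x$ and $\beta(t)^{m_\beta}\neq1$ for all $\beta\neq\pm\alpha$. This is possible because the transversal points form a nonempty set of dimension $e-3$. Recall that $h\in H(X)$. As in Lemma \ref{L:rank1}, over the completed local ring of $X$ at $x$ we can conjugate $\gamma_s$ and $h$ into subgroups of semi-simple rank one. Let $\psi$ and $m_\alpha\psi'$ be the logarithms of their images in $\mathrm{PGL}_2$. Then $\psi$ and $\psi'$ satisfy the hypotheses of Lemma \ref{L:node}.

Along a line of our family over $(x,s)$, the fiber $\widetilde O_s$ is a small resolution of $\Spec\mathcal O'$, with this line as its closed fiber. The degree on the line identifies $\mathrm{Cl}(\mathcal O')$ with $\Z$. Since $o$ restricts to $o_s$, the bundle $L_{\alpha'}$ is there the square of the eigenline of $\psi'$. By Lemma \ref{L:node}, its degree is $0$ or $\pm2$.
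\end{proof}

\vskip1mm
\noindent {\bf 5. Conclusion.} Suppose first that $c\neq0$. By Proposition \ref{P:c}, all the $m_\alpha$ are equal, and $c\alpha'=\epsilon\alpha$ for a fixed sign $\epsilon$. Identify $T'$ with the torus of $\gamma$ in $\sG_1$ by $\alpha'\mapsto\epsilon\alpha$. This realization has invariant $c$. It is integral along the discriminant, because $\log\gamma$ is adapted. By Proposition \ref{P:class} and (\ref{E:const}), the groups $H$ and $\sG_1$ become isomorphic over the fraction field of $R$.

Suppose next that $c=0$. Let $\varphi\in\Lie T'$ be the image of $\log\gamma$. It is adapted along the discriminant, so $o_\varphi$ is integral there. The root bundles of $o_\varphi$ are pulled back from an open subset of the Cartan subalgebra, so $c(o_\varphi)=0$. Hence $H$ becomes isomorphic over the fraction field of $R$ to the quasi-split adjoint $K$-group $H_0$ of type $\Phi'$ with the same action on the Dynkin diagram as $G$.

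The fraction field of $R$ embeds into an iterated Laurent series field over $K$. By the uniqueness of reduction, adjoint $K$-groups that are isomorphic over such a field are isomorphic over $K$. We have thus proved that
$$\sG_2\simeq\sG_1\qquad\text{or}\qquad\sG_2\simeq H_0.$$

Assume that $\sG_1\not\simeq\sG_2$. Interchanging $\Gamma_1$ and $\Gamma_2$, we see that both hulls are quasi-split, with the same action on the Dynkin diagram. They must therefore have different types. So their types are $\textsf{B}_r$ and $\textsf{C}_r$, and both groups are split. \hfill$\Box$

\end{document}
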